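\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\SBP}{\mathsf{SBP}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\Sink}{\mathsf{Sink}}
\newcommand{\cD}{\mathcal{D}}
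\newcommand{\rk}{\operatorname{rank}^{+}}
\DeclareMathOperator{\polylog}{polylog}

\title{Small Corruption Without Merlin--Arthur Proofs:\\
Separations for Total Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a total Boolean function whose corruption bound, or
equivalently whose $\SBP$ communication cost, is $O(\log^3 n)$, while the
AND of two copies has cost $\widetilde\Omega(n^{1/3})$. It follows that
$\MA\subsetneq\SBP\subsetneq\AM$ for total functions, and that the
corruption bound can underestimate Merlin--Arthur communication
exponentially even without a promise. We also give a total function in
$(\NP\cap\BPP)\setminus\RP$, and a total function whose approximate
nonnegative rank is polynomial at every error above $1/4$ and exponential
at every error below $1/4$. The first two constructions combine cheat
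sheets and fully linear PCPs with the pigeonhole principle.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Two-party communication complexity~\cite{Yao79} measures how many bits
Alice, holding $x\in\bits^n$, and Bob, holding $y\in\bits^n$, must exchange
to evaluate $F(x,y)$. A Merlin--Arthur protocol also gives them a proof that
$F(x,y)=1$, which they check with a randomized protocol. The class $\MA$
consists of the functions for which $\polylog n$ bits of proof and
communication suffice. If the prover sees the random coins before writing
the proof, one obtains $\AM$~\cite{BFS86}.

The standard lower bound for $\MA$ is the \emph{corruption} method. One
finds a distribution under which every large rectangle contains a
substantial share of $0$-inputs, as in Razborov's proof for
disjointness~\cite{Raz92}. Klauck~\cite{Kla03} showed that Merlin--Arthur
cost is at least the square root of the corruption bound, up to a constant
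factor. G\"o\"os and Watson~\cite{GW16} identified the corruption bound with
the communication version of the class $\SBP$~\cite{BGM06}. An $\SBP$
protocol may accept with very small probability, provided that it accepts
$1$-inputs twice as often as $0$-inputs. The three classes satisfy
\[
 \MA\subseteq\SBP\subseteq\AM .
\]
So the corruption method characterizes efficient Merlin--Arthur
communication exactly when $\MA=\SBP$.

For partial functions both containments are strict. Klauck~\cite{Kla11}
gave a promise problem in $\AM$ outside $\SBP$. G\"o\"os, Lovett, Meka,
Watson, and Zuckerman~\cite{GLMWZ16} then proved that $\SBP$ is not closed
under intersection, whereas $\MA$ and $\AM$ are. These examples rely on
their promises, and promises can change the relations between classes. For
instance, $\NP\cap\mathsf{coNP}=\mathsf{P}$ holds for total
functions~\cite{AUY83} and fails for partial ones. To our knowledge, it has
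remained open whether $\MA=\SBP$ for total functions, and whether $\SBP$ is
closed under intersection there.

A related question concerns approximate nonnegative rank, the smooth
version of the corruption bound. Kol, Moran, Shpilka, and
Yehudayoff~\cite{KMSY14} asked whether its error parameter can be reduced
efficiently. For partial functions, error reduction can cost an exponential
increase in rank~\cite{GLMWZ16}. For total functions, the best lower bound
we know of is quasipolynomial: G\"o\"os, Kiefer, and Yuan~\cite{GKY22} found
matrices with rank $r$ at error $1/4$ and rank
$r^{\widetilde\Omega(\log r)}$ at a smaller constant error. This leaves open
whether the logarithms of the two ranks are always polynomially related.

We answer all of these questions in the negative, with exponential gaps.

\subsection{Our results}

We use the name of a class for the corresponding cost measure as well.
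Write $F\wedge F$ for the AND of two copies of $F$ on separate inputs. Each
statement below holds for infinitely many input lengths $n$.

\begin{theorem}\label{thm:main}
There are explicit total functions $F:\bits^n\times\bits^n\to\bits$ with
\[
 \SBP(F)=O(\log^3 n)
 \qquad\text{and}\qquad
 \SBP(F\wedge F)=\widetilde\Omega(n^{1/3}).
\]
In particular, $\SBP$ is not closed under intersection for total functions.
\end{theorem}

The two functions $F$ and $F\wedge F$ separate $\SBP$ from its two
neighbors.

\begin{corollary}\label{cor:ma}
The functions of Theorem~\ref{thm:main} satisfy
\[
 \MA(F)=\widetilde\Omega(n^{1/6}),\qquad
 \MA(\lnot F)=O(\log n),\qquad
 \AM(F\wedge F)=O(\log^3 n).
\]
In particular, $\MA\subsetneq\SBP\subsetneq\AM$ for total functions.
\end{corollary}

A variant of the construction shows that short certificates and an
efficient two-sided-error protocol, taken together, do not yield an
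efficient one-sided-error protocol.

\begin{theorem}\label{thm:rp}
There are explicit total functions $G:\bits^n\times\bits^n\to\bits$ with
\[
 \NP(G)=O(\log^2 n),\qquad \BPP(G)=O(\log^2 n),\qquad
 \RP(G)=\widetilde\Omega(n^{1/3}).
\]
In particular, $\RP\subsetneq\NP\cap\BPP$ for total functions.
\end{theorem}

One lemma used in these lower bounds also settles the question about error
reduction. Let $\rk_\eps$ denote $\eps$-approximate nonnegative rank.

\begin{theorem}\label{thm:rank}
There are explicit total functions $H:\bits^n\times\bits^n\to\bits$ such
that, for every constant $\eps\in(0,1/2)$,
\[
 \rk_\eps(H)\le n^{O(1)}\quad\text{if }\eps>\tfrac14,
 \qquad
 \rk_\eps(H)\ge 2^{\Omega(\sqrt n)}\quad\text{if }\eps<\tfrac14 .
\]
\end{theorem}

Theorem~\ref{thm:rank} does not address error reduction between two
constants below $1/4$. It also does not address the variant in which both a
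function and its complement are assumed to have small rank.

\subsection{Proof overview}

Cheat sheets were introduced by Aaronson, Ben-David, and
Kothari~\cite{ABK16} and adapted to communication by Anshu et
al.~\cite{ABB16}. Gavinsky~\cite{Gav26} filled the cells of a cheat sheet
with the fully linear PCPs of Boneh et al.~\cite{BBCGI19}, so that one cell
can be tested with logarithmic communication. This gave an exponential
quantum advantage for a total function; see also Le Gall~\cite{LeG26}. Wang
and Wu~\cite{WW26} used such cells to prove
$\BPP\not\subseteq\mathsf{P}^{\NP}$ for total functions. We use the same
kind of cell, and a weighted form of the observation in~\cite{Gav26,WW26}
that a large rectangle constrains only a few cells.

\paragraph{Complementing the cheat sheet.}
In a cheat sheet, cell $h$ can be valid only when the base input lies in a
promise set $P_h$. The statement that some cell is valid is always in $\MA$,
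since Merlin can name the cell. We therefore take $F=1$ when \emph{no} cell
is valid. This creates a difficulty for the upper bound. An $\SBP$ protocol
for $F$ must accept every input that violates all the promises, so a
protocol that works only under a promise is no longer enough.

\paragraph{Collisions exist without a promise.}
Our base input encodes $2m^2$ records, each with one of $m^2$ keys. Every
pair of records with equal keys receives one of $m$ colors. On every input
there are at least $m^2$ such collisions, so some color occurs at least $m$
times. The promise $P_h$ requires all colors other than $h$ to occur at most
$3m/4$ times. The protocol guesses a color, guesses $O(\log m)$ collisions
of that color, and tries to refute the corresponding cell. If no cell is
valid, a frequent color gives enough acceptance probability. If cell $h$ is
valid, it cannot be refuted, and the other colors are too rare to matter.

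\paragraph{Two copies can compensate for each other.}
We approximate any efficient protocol by nonnegative combinations of short
conjunctions in the base input, using the junta theorem of~\cite{GLMWZ16}.
Start from a random two-to-one assignment of keys. Planting the promise
$P_h$ lowers the probability of a conjunction by a factor of at most $2$ for
each collision it sees. Making the keys four-to-one raises it by a factor of
about $3$ for each collision. Given a conjunction on two copies, we plant
the promise in the copy where it sees fewer collisions, and make the other
copy four-to-one. This produces $0$-inputs of $F\wedge F$ on which the
conjunction is almost as likely as before. Trading one copy against the
other is also the mechanism behind the partial-function result
of~\cite{GLMWZ16}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$, and $\oplus$ for bitwise XOR. The symbols
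$\log$ and $\ln$ denote the binary and natural logarithms, and
$\widetilde\Omega$ hides polylogarithmic factors. The restriction of a
string $u$ to a set $S$ of coordinates is $u_S$. For a distribution $\cD$
and a function $J$, we write $\cD(J)=\E_{z\sim\cD}J(z)$. For functions $a$
and $b$ of Alice's and Bob's inputs, $a\otimes b$ is the function
$(u,v)\mapsto a(u)b(v)$.

\paragraph{Communication models.}
Randomized protocols use public coins, and their output is determined by the
coins and the transcript. After the coins of a $c$-bit protocol are fixed,
its accepted inputs form a disjoint union of at most $2^c$ rectangles.

The cost $\BPP(F)$ is the communication needed for error at most $1/3$. The
cost $\RP(F)$ is defined in the same way, with no error allowed on
$0$-inputs. In the models $\NP$, $\MA$, and $\AM$, both players receive a
proof, and its length is added to the communication. Verification is
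deterministic for $\NP$ and has error at most $1/3$ for $\MA$ and $\AM$.
Only in $\AM$ may the proof depend on the coins.

The cost $\SBP(F)$ is the least value of $c+\log(1/\alpha)$ such that some
$c$-bit randomized protocol accepts every $1$-input with probability at
least $\alpha$ and every $0$-input with probability at most $\alpha/2$. Each
class consists of the families of total functions of cost $\polylog n$.

Finally, $\rk_\eps(F)$ is the least number of entrywise nonnegative rank-one
matrices whose sum is within $\eps$ of the $0/1$ matrix of $F$ in every
entry.

\paragraph{The junta theorem.}
For $x,y\in(\bits^B)^M$, let $\IP(x,y)\in\bits^M$ be the string whose $i$-th
bit is $\langle x_i,y_i\rangle\bmod 2$. We write $(x,y)\sim z$ when $(x,y)$
is uniform subject to $\IP(x,y)=z$. A \emph{conical $d$-junta} is a
nonnegative linear combination of conjunctions of at most $d$ literals.

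\begin{fact}[{\cite[Junta Theorem]{GLMWZ16}}]\label{fact:junta}
There is a constant $\kappa>0$ such that the following holds for all large
$M$, all $B\ge100\log M$, and all $d\ge1$. For every rectangle
$R\subseteq(\bits^B)^M\times(\bits^B)^M$ there is a conical $d$-junta $J$
such that, for all $z\in\bits^M$,
\[
 \Big|\Pr_{(x,y)\sim z}[(x,y)\in R]-J(z)\Big|
 \le 2^{-\kappa B}J(z)+2^{-\kappa dB}.
\]
\end{fact}

\paragraph{Entropy.}
For a random bit string $X$, let $\Delta(X)$ be its relative entropy from
the uniform distribution, in nats. Pinsker's inequality says that the total
variation distance $\delta$ between $X$ and the uniform distribution
satisfies $2\delta^2\le\Delta(X)$. We use Shearer's lemma in the following
form.

\begin{fact}[{\cite{CGFS86}}]\label{fact:shearer}
If each coordinate belongs to at most two of the sets $S_1,\dots,S_m$, then
$\sum_h\Delta(X_{S_h})\le2\Delta(X)$.
\end{fact}

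\section{Totalization via colored collisions}
\label{sec:construction}

Fix a sufficiently large integer $k$, and put
\[
 m=2^k,\qquad N=2m^2,\qquad L=4kN,\qquad B=100\lceil\log(2L)\rceil .
\]
Note that $B=\Theta(k)$. We identify $\bits^k$ with $[m]$.

\subsection{The base problem}

We read a string $z\in\bits^L$ as a list of $N$ \emph{records}. Each record
has a \emph{key} of $2k$ bits, a \emph{tag} of $k$ bits, and a \emph{vote}
of $k$ bits. The votes are needed only for Theorem~\ref{thm:rp}.

A \emph{collision} is an unordered pair of distinct positions whose records
have the same key. Its \emph{color} is the XOR of the two tags. Let $C_h(z)$
be the number of collisions of color $h$. We call $z$ \emph{paired} if every
key occurs exactly twice.

\begin{claim}\label{clm:pigeon}
For every $z\in\bits^L$ there is a color $h$ with $C_h(z)\ge m$.
\end{claim}

\begin{proof}
A key that occurs $r$ times gives $\binom r2\ge r-1$ collisions. Summing over
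the $m^2$ keys gives at least $N-m^2=m^2$ collisions, and there are $m$
colors.
\end{proof}

\begin{definition}
For $h\in[m]$, define two subsets of $\bits^L$.
\begin{itemize}[itemsep=2pt]
\item $z\in P_h$ if $z$ is paired and $C_{h'}(z)\le3m/4$ for every
$h'\ne h$.
\item $z\in Q_h$ if $z$ is paired, every collision has color $h$, and at
least $N/3$ votes equal $h$.
\end{itemize}
\end{definition}

Alice and Bob hold $x,y\in(\bits^B)^L$, and their base input is
$z=\IP(x,y)$. They can both learn any one record with $O(kB)=O(k^2)$ bits of
communication.

\begin{lemma}\label{lem:circuit}
For each $h$, the predicates $\IP(x,y)\in P_h$ and $\IP(x,y)\in Q_h$ have
fan-in two Boolean circuits of size $m^2k^{O(1)}$.
\end{lemma}

\begin{proof}
Computing $z$ takes $O(LB)$ gates. Sort the records by key with a network of
$O(N\log^2N)$ comparators~\cite{Bat68}. The string is paired exactly when
positions $2j-1$ and $2j$ hold the $j$-th key, for all $j$. In that case the
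colors are the XORs of the tags in these pairs of positions.

For $P_h$, sort the colors. A color other than $h$ occurs more than $3m/4$
times exactly when two entries at distance $3m/4$ in the sorted list are
equal to each other and differ from $h$. For $Q_h$, compare all colors and
votes with $h$, and count the matching votes.
\end{proof}

\subsection{Certificates}

The next lemma is the fully linear PCP of~\cite{BBCGI19}, in the form used
in~\cite{Gav26,WW26}. A proof is included in Appendix~\ref{app:pcp}.

\begin{lemma}\label{lem:pcp}
Let $\Gamma(x,y)$ be a fan-in two circuit of size at most $S$. There are a
length $\ell=\Theta(S\log S)$, depending only on $S$, and a notion of a
string $\pi\in\bits^\ell$ being \emph{valid for $(x,y)$}, with the following
properties.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item Exactly one string is valid if $\Gamma(x,y)=1$. No string is valid if
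$\Gamma(x,y)=0$.
\item Suppose Alice holds $(x,\pi_A)$ and Bob holds $(y,\pi_B)$. There is a
test using $O(\log S)$ public random bits and $O(\log S)$ bits of
communication. It always passes if $\pi_A\oplus\pi_B$ is valid, and
otherwise fails with probability at least $0.99$.
\end{enumerate}
\end{lemma}

We apply the lemma to the circuits of Lemma~\ref{lem:circuit}, with a common
size bound $S$ satisfying $m^2\le S\le m^2k^{O(1)}$.

\subsection{The total functions}

In addition to $x$ and $y$, the players hold tables $u=(u_1,\dots,u_m)$ and
$v=(v_1,\dots,v_m)$ with entries in $\bits^\ell$. The content of \emph{cell}
$h$ is $u_h\oplus v_h$.

\begin{definition}\label{def:total}
Call cell $h$ valid if its content is valid for $(x,y)$ with respect to the
circuit for $P_h$. Set
\[
 F(x,u;y,v)=
 \begin{cases}
  1,&\text{if no cell is valid},\\
  0,&\text{otherwise}.
 \end{cases}
\]
The function $G$ is defined in the same way, with $Q_h$ in place of $P_h$.
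\end{definition}

Both functions are total. Each player holds $n=LB+m\ell$ bits, so
\begin{equation}\label{eq:size}
 k=\Theta(\log n)\qquad\text{and}\qquad m=\widetilde\Omega(n^{1/3}).
\end{equation}
By Lemma~\ref{lem:pcp}(i), for either function and every fixed $(x,y)$,
independent uniform tables satisfy
\begin{equation}\label{eq:uniform}
 \Pr_{u,v}[\text{some cell is valid}]\le m2^{-\ell}\le0.01 .
\end{equation}

\section{Efficient Protocols}
\label{sec:upper}

\begin{theorem}\label{thm:upperF}
We have $\SBP(F)=O(k^3)$, $\AM(F\wedge F)=O(k^3)$, and $\MA(\lnot F)=O(k)$.
\end{theorem}

\begin{proof}
\textbf{Protocol.} Put $t=3k+3$ and $T=\binom N2$.
\begin{enumerate}[label=\Roman*.,itemsep=2pt]
\item The players choose a uniform color $h$ and $t$ independent uniform
unordered pairs of distinct positions.
\item They read the records in these positions, and test cell $h$.
\item They accept if all $t$ pairs are collisions of color $h$ and the test
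\emph{fails}.
\end{enumerate}

\textbf{Correctness.} Let $\phi_h$ be the probability that the test of cell
$h$ fails. The protocol accepts with probability
\[
 \frac1m\sum_{h=1}^m\Big(\frac{C_h(z)}T\Big)^t\phi_h .
\]
Put $\alpha=0.99\,m^{-1}(m/T)^t$. If $F=1$, then $\phi_h\ge0.99$ for all
$h$, and Claim~\ref{clm:pigeon} gives acceptance probability at least
$\alpha$.

If $F=0$, some cell $h_0$ is valid. Then $\phi_{h_0}=0$ and $z\in P_{h_0}$.
The acceptance probability is therefore at most $(3/4)^t(m/T)^t$. This is at
most $\alpha/2$, because
\[
 m(3/4)^t=2^k(27/64)^{k+1}\le27/64<0.99/2 .
\]

\textbf{Cost.} The communication is $O(tk^2)=O(k^3)$, and
$\log(1/\alpha)=O(k^2)$.

\textbf{The other two bounds.} The coins of this protocol are uniform on a
set $\Omega$ of size $2^{O(k^2)}$. At least $\alpha|\Omega|$ of them are
accepting on a $1$-input, and at most half that number on a $0$-input. The
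players can check whether given coins are accepting with $O(k^3)$ bits. The
set lower bound protocol of Goldwasser and Sipser~\cite{GS86} thus gives an
$\AM$ protocol for $F$ of cost $O(k^3)$ and any fixed positive error. Running
it on both copies gives the bound for $F\wedge F$. For $\lnot F$, Merlin
names a valid cell and the players test it.
\end{proof}

\begin{theorem}\label{thm:upperG}
We have $\NP(G)=O(k^2)$ and $\BPP(G)=O(k^2)$.
\end{theorem}

\begin{proof}
A proof that $G=1$ consists of two positions and a value of the test's
coins. The players check that the positions form a collision, compute its
color $h$, and check that the test of cell $h$ fails with these coins. If
$G=1$, such a proof exists, since there is a collision and every cell is
invalid. If cell $h_0$ is valid, then $z\in Q_{h_0}$. Every collision then
has color $h_0$, and the test of this cell never fails, so no proof is
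accepted.

For the randomized protocol, the players read six independent random records
and test the cells named by their votes. They output $0$ if any of the tests
passes. If $G=1$, they err with probability at most $0.06$. If cell $h_0$ is
valid, at least a third of the votes name it, so they err with probability
at most $(2/3)^6$.
\end{proof}

\section{Lower Bounds}
\label{sec:lower}

This section proves the following theorem, and then derives
Theorem~\ref{thm:rank}.

\begin{theorem}\label{thm:lower}
For all large $k$, both $\SBP(F\wedge F)$ and $\RP(G)$ exceed $m/2000$.
\end{theorem}

Together with \eqref{eq:size} and Section~\ref{sec:upper}, this gives
Theorems~\ref{thm:main} and~\ref{thm:rp}.

It also gives Corollary~\ref{cor:ma}. Suppose $\MA(F)=c$, and pad proofs to
length $c$. Repeating the verification reduces its error to $2^{-2c-3}$ with
$O(c^2)$ communication. For $F\wedge F$, guess both proofs uniformly and
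verify them. This accepts $1$-inputs with probability at least $2^{-2c-1}$
and $0$-inputs with probability at most $2^{-2c-3}$. Hence
$\SBP(F\wedge F)=O(c^2)$, and $c=\Omega(\sqrt m)$.

\medskip
We need three lemmas. The first trims a weight function so that its marginal
on a given set of coordinates never exceeds its mean. Shearer's lemma is
used here as in the corruption bound of Chattopadhyay, Mande, and
Sherif~\cite{CMS20}. Trimming makes the resulting estimate two-sided.

Let $S_1,\dots,S_m$ be subsets of a finite set $E$, with each element of $E$
in at most two of them. Let $a:\bits^E\to[0,1]$ have mean $\bar a>0$. With
$u$ and $\sigma\in\bits^{S_h}$ uniform, define
\[
 \rho_h(\sigma)=\frac{\E[a(u)\mid u_{S_h}=\sigma]}{\bar a},\qquad
 a_h(u)=\frac{a(u)}{\max\{1,\rho_h(u_{S_h})\}},\qquad
 \delta_h(a)=1-\E_\sigma\min\{1,\rho_h(\sigma)\}.
\]
If $\bar a=0$, put $a_h=0$ and $\delta_h(a)=0$. In all cases
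$0\le a_h\le a$.

\begin{lemma}\label{lem:flat}
Let $a,b:\bits^E\to[0,1]$, and fix any strings $s_h\in\bits^{S_h}$. For
independent uniform $u$ and $v$, put
$e_h=\E[a_h(u)b_h(v)\mid(u\oplus v)_{S_h}=s_h]$. Then
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item $\sum_h\delta_h(a)^2\le\ln(1/\bar a)$, and likewise for $b$;
\item $\bar a\bar b\,(1-\delta_h(a)-\delta_h(b))\le e_h\le\bar a\bar b$ for
every $h$;
\item $\frac1m\sum_he_h\ge(1-\gamma)\bar a\bar b-e^{-\gamma^2m/2}$ for every
$\gamma\in(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), assume $\bar a>0$, and let $X$ have density $a/\bar a$ with respect
to the uniform distribution. This density is at most $1/\bar a$, so
$\Delta(X)\le\ln(1/\bar a)$. The marginal $X_{S_h}$ has density $\rho_h$,
and its distance from uniform is $\delta_h(a)$. Pinsker's inequality and
Fact~\ref{fact:shearer} give (i).

Parts (ii) and (iii) are trivial if $\bar a\bar b=0$, so assume otherwise.
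Let $\rho'_h$ be the marginal density for $b$. Under the conditioning,
$\sigma=u_{S_h}$ is uniform, $v_{S_h}=\sigma\oplus s_h$, and all other
coordinates are independent and uniform. Therefore
\[
 e_h=\bar a\bar b\;\E_\sigma\big[
 \min\{1,\rho_h(\sigma)\}\cdot\min\{1,\rho'_h(\sigma\oplus s_h)\}\big].
\]
Since $p+q-1\le pq\le1$ for $p,q\in[0,1]$, we obtain (ii).

Part (iii) is trivial if $\bar a\bar b<e^{-\gamma^2m/2}$. Otherwise, (i) and
Cauchy--Schwarz give
\[
 \frac1m\sum_h\big(\delta_h(a)+\delta_h(b)\big)
 \le\sqrt{\frac2m\ln\frac1{\bar a\bar b}}\le\gamma ,
\]
and (iii) follows from (ii).
\end{proof}

The second lemma removes the tables from a protocol. From now on, put
$d=m/4$. Let $M\in\{L,2L\}$. Consider a $c$-bit randomized protocol on
inputs $(x,u)$ and $(y,v)$, where $x,y\in(\bits^B)^M$ and $u,v$ are tables
of $m$ bit strings of a common length.

Let $p(z)$ be its acceptance probability when $(x,y)\sim z$ and the tables
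are independent and uniform. For a function $s$ that assigns a cell content
to each pair $(x,y)$, define $p_{h,s}(z)$ in the same way, but with tables
that are uniform subject to $u_h\oplus v_h=s(x,y)$.

\begin{lemma}\label{lem:transfer}
There are conical $d$-juntas $J_1,\dots,J_m$ such that, for all $z$, $h$,
and $s$,
\begin{gather}
 0.8\,p(z)-2^{c-m/200}\le\frac1m\sum_{j=1}^mJ_j(z)\le1.1\,p(z)+2^{c-m},
 \label{eq:avg}\\
 J_h(z)\le3\,p_{h,s}(z)+2^{c-m}.\label{eq:minor}
\end{gather}
\end{lemma}

\begin{proof}
Fix the coins and an accepting rectangle $R=U\times V$. Let
$a^x(u)=\ind\{(x,u)\in U\}$ and $b^y(v)=\ind\{(y,v)\in V\}$, and let $f(x)$
and $g(y)$ be their means. We apply Lemma~\ref{lem:flat} with $S_h$ the set
of coordinates of the $h$-th table entry. Define
\[
 f_h(x)=f(x)\,\ind\{\delta_h(a^x)\le1/4\},\qquad
 g_h(y)=g(y)\,\ind\{\delta_h(b^y)\le1/4\}.
\]
By Lemma~\ref{lem:flat}(ii), for all $x$, $y$, and $s$,
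\begin{equation}\label{eq:cell}
 \Pr_{u,v}\big[((x,u),(y,v))\in R\;\big|\;u_h\oplus v_h=s(x,y)\big]
 \ge\tfrac12f_h(x)g_h(y).
\end{equation}
By Lemma~\ref{lem:flat}(i), at most $16\ln(1/(f(x)g(y)))$ indices $h$
violate one of the two conditions on $\delta_h$. This number is at most
$m/10$ when $f(x)g(y)\ge e^{-m/160}$. Hence, for all $x$ and $y$,
\begin{equation}\label{eq:most}
 0.9f(x)g(y)-e^{-m/160}\le\frac1m\sum_hf_h(x)g_h(y)\le f(x)g(y).
\end{equation}

Let $q_h(z)$ be the quantity $\E_{(x,y)\sim z}[f_h(x)g_h(y)]$, summed over
the accepting rectangles and averaged over the coins. From \eqref{eq:cell}
and \eqref{eq:most} we get
\begin{equation}\label{eq:q}
 q_h\le2p_{h,s},\qquad
 0.9p-2^ce^{-m/160}\le\frac1m\sum_hq_h\le p .
\end{equation}
Each $f_h\otimes g_h$ is a convex combination of rectangle indicators,
because
\[
 f_h(x)g_h(y)=\int_0^1\!\!\int_0^1
 \ind\{f_h(x)>\xi\}\,\ind\{g_h(y)>\zeta\}\,d\xi\,d\zeta .
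\]
Thus $q_h$ is a nonnegative combination of functions
$z\mapsto\Pr_{(x,y)\sim z}[(x,y)\in R']$, where the $R'$ are rectangles and
the total weight is at most $2^c$. Apply Fact~\ref{fact:junta} to each $R'$,
and let $J_h$ be the same combination of the resulting juntas. For large $k$
we have $2^{-\kappa B}\le0.01$ and $\kappa dB\ge2m$. So
\[
 0.99J_h-2^{c-2m}\le q_h\le1.01J_h+2^{c-2m}.
\]
Substituting this in \eqref{eq:q} proves both inequalities for large $m$.
\end{proof}

The third lemma compares four distributions on $\bits^L$. An assignment of
keys to the $N$ positions is \emph{$r$-to-one} if every key occurs $r$ times
or not at all.
\begin{itemize}[itemsep=2pt]
\item In $\cD$, the keys form a uniform two-to-one assignment. Tags and votes
are independent and uniform.
\item In $\cD^+$, the keys form a uniform four-to-one assignment. Tags and
votes are independent and uniform.
\item To sample $\cD_h$, start from $\cD$. Independently for each collision,
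with probability $1/2$, overwrite the later tag so that the color becomes
$h$.
\item To sample $\cD'_h$, start from $\cD$ and do this to every collision.
Then overwrite each vote by $h$ independently with probability $1/2$.
\end{itemize}
Under $\cD_h$, each $C_{h'}$ with $h'\ne h$ is binomial with mean $m/2$.
Under $\cD'_h$, each vote equals $h$ with probability at least $1/2$. The
Chernoff and Hoeffding bounds give
\begin{equation}\label{eq:promise}
 \Pr_{\cD_h}[z\notin P_h]\le me^{-m/24},\qquad
 \Pr_{\cD'_h}[z\notin Q_h]\le e^{-m^2/9}.
\end{equation}

\begin{lemma}\label{lem:juntas}
Let $h\in[m]$. Every conical $d$-junta $J$ on $\bits^L\times\bits^L$
satisfies
\begin{equation}\label{eq:and}
 (\cD\times\cD)(J)\le\tfrac{16}{15}
 \big[(\cD_h\times\cD^+)(J)+(\cD^+\times\cD_h)(J)\big].
\end{equation}
Every conical $d$-junta $J$ on $\bits^L$ satisfies
\begin{equation}\label{eq:one}
 \cD(J)\le2^d\,\cD'_h(J)+\tfrac{16}{45}\,\cD^+(J).
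\end{equation}
\end{lemma}

\begin{proof}
A \emph{pattern} $\sigma$ specifies the full records in a set $I$ of at most
$d$ positions. We identify it with its indicator function. A conjunction of
at most $d$ literals is a sum of patterns or, on two copies, a sum of
products of two patterns. So it suffices to treat these.

Suppose $\cD(\sigma)>0$. Then no key occurs more than twice in $\sigma$. Let
$\nu=\nu(\sigma)$ be the number of collisions in $\sigma$, so that it has
$j=|I|-\nu$ distinct keys. We claim that
\begin{equation}\label{eq:ratios}
 \cD^+(\sigma)\ge\tfrac{15}{16}\,3^{\nu}\,\cD(\sigma),\qquad
 \cD_h(\sigma)\ge2^{-\nu}\,\cD(\sigma),\qquad
 \cD'_h(\sigma)\ge2^{-d}\,\cD(\sigma)\ \text{ if }\nu=0 .
\end{equation}

For the first inequality we count as in the collision lower
bound~\cite{AS04}. Put $K=m^2$, and write $(K)_j=K(K-1)\cdots(K-j+1)$. A
uniform $r$-to-one assignment agrees with the keys of $\sigma$ with
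probability
\[
 \frac{(N/r)_j}{(K)_j}\cdot\frac{r^j(r-1)^\nu}{(N)_{|I|}} .
\]
The first factor is the probability that all $j$ keys are used. The second
is the conditional probability that they occupy the prescribed positions.
The ratio between the values at $r=4$ and $r=2$ is
\[
 3^\nu\prod_{i=0}^{j-1}\frac{K-2i}{K-i}
 \ge3^\nu\Big(1-\sum_{i=0}^{j-1}\frac{2i}K\Big)
 \ge3^\nu\Big(1-\frac{d^2}K\Big)=\tfrac{15}{16}\,3^\nu .
\]

For the other two inequalities, condition on a two-to-one assignment that
agrees with $\sigma$. The tags of different collisions are independent. If a
collision has exactly one position in $I$, the tag in that position is
uniform under $\cD$, $\cD_h$, and $\cD'_h$. If it has both positions in $I$,
each value of its two tags is at least half as likely under $\cD_h$ as under
$\cD$. Likewise, each value of a vote is at least half as likely under
$\cD'_h$ as under $\cD$. This proves \eqref{eq:ratios}.

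For \eqref{eq:and}, take patterns $\sigma$ and $\tau$ of positive
probability under $\cD$. By symmetry, assume $\nu(\sigma)\le\nu(\tau)$. Then
\[
 \cD_h(\sigma)\,\cD^+(\tau)
 \ge\tfrac{15}{16}\,2^{-\nu(\sigma)}3^{\nu(\tau)}\,\cD(\sigma)\cD(\tau)
 \ge\tfrac{15}{16}\,\cD(\sigma)\cD(\tau).
\]
For \eqref{eq:one}, use the third inequality of \eqref{eq:ratios} when
$\nu=0$, and the first when $\nu\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\subsubsection*{The function $F\wedge F$.}
Suppose $\SBP(F\wedge F)\le m/2000$. Run the protocol five times, and accept
if every run accepts. The new protocol uses $c$ bits, accepts $1$-inputs
with probability at least $\beta$, and accepts $0$-inputs with probability
at most $\beta/32$, where
\begin{equation}\label{eq:budget}
 c+\log(1/\beta)\le m/400 .
\end{equation}
Regard the $h$-th cells of the two copies as one cell of length $2\ell$. Let
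$J_1,\dots,J_m$ be given by Lemma~\ref{lem:transfer} with $M=2L$.

\medskip
\textbf{Step 1.} We bound the juntas from below. With uniform tables,
\eqref{eq:uniform} shows that $F\wedge F=1$ with probability at least
$0.98$. So $p\ge0.98\beta$ everywhere, and \eqref{eq:avg} gives
\[
 \frac1m\sum_h(\cD\times\cD)(J_h)\ge0.78\beta-2^{c-m/200}.
\]

\textbf{Step 2.} We bound them from above by planting a valid cell. Fix $h$.
Choose $s$ so that, whenever the first base input lies in $P_h$, the first
half of $s(x,y)$ is the valid content for cell $h$ of the first copy. All
inputs obtained in this way are $0$-inputs. Hence
$p_{h,s}(z,z')\le\beta/32$ for all $z\in P_h$ and all $z'$. By
\eqref{eq:minor} and \eqref{eq:promise},
\[
 (\cD_h\times\cD^+)(J_h)\le\frac{3\beta}{32}+3me^{-m/24}+2^{c-m}.
\]
The junta $J_h$ does not depend on $s$. We may therefore plant in the second
copy instead, and obtain the same bound for $(\cD^+\times\cD_h)(J_h)$.

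\medskip
\textbf{Step 3.} Apply \eqref{eq:and} to each $J_h$, and average over $h$.
Steps 1 and 2 give
\[
 0.78\beta-2^{c-m/200}\le0.2\beta+7me^{-m/24}+3\cdot2^{c-m}.
\]
By \eqref{eq:budget}, each of the three error terms is $o(\beta)$. This is a
contradiction for large $m$.

\subsubsection*{The function $G$.}
Suppose $\RP(G)\le m/2000$. Run the protocol five times, and accept if some
run accepts. The new protocol uses $c\le m/400$ bits, never accepts a
$0$-input, and accepts $1$-inputs with probability at least $0.99$. By
\eqref{eq:uniform}, we have $0.98\le p\le1$ everywhere.
Lemma~\ref{lem:transfer} with $M=L$ gives juntas with
\[
 \frac1m\sum_h\cD(J_h)\ge0.78-o(1),\qquad
 \frac1m\sum_h\cD^+(J_h)\le1.1+o(1).
\]
For each $h$, let $s(x,y)$ be the valid content of cell $h$ whenever
$\IP(x,y)\in Q_h$. Then $p_{h,s}$ vanishes on $Q_h$. By \eqref{eq:minor} and
\eqref{eq:promise},
\[
 2^d\,\cD'_h(J_h)\le2^{m/4}\big(3e^{-m^2/9}+2^{c-m}\big)=o(1).
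\]
Averaging \eqref{eq:one} over $h$ now gives
$0.78\le\frac{16}{45}\cdot1.1+o(1)$, which is false for large $m$. This
completes the proof of Theorem~\ref{thm:lower}.\qed

\subsection{Proof of Theorem~\ref{thm:rank}}

In this subsection $m$ is any large integer. Let $E$ be the edge set of the
complete graph on $[m]$, and read a string in $\bits^E$ as an orientation of
the edges. Let $S_i$ be the set of edges at vertex $i$, and let
$s_i\in\bits^{S_i}$ direct all of them towards $i$. Each edge belongs to two
of the sets $S_i$.

The function $\Sink(z)$ of Chattopadhyay, Mande, and Sherif~\cite{CMS20}
equals $1$ if $z_{S_i}=s_i$ for some $i$. There is at most one such $i$.
Following the use of the OR of two copies in~\cite{GKY22}, we put
\[
 H(u,u';v,v')=\Sink(u\oplus v)\vee\Sink(u'\oplus v'),\qquad n=m(m-1).
\]

\subsubsection*{Error above $1/4$.}
Let $q$ be the least power of two with $q\ge m^2/(\eps-1/4)$. Read
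$u_{S_i}\oplus s_i$ and $v_{S_i}$ as the coefficients of two polynomials of
degree less than $m$ over $\F_q$. Let $T_i$ be the fraction of points at
which they agree. Then $T_i$ is a sum of $q^2$ nonnegative rank-one
matrices, one for each point and each common value. It equals $1$ if $i$ is
a sink of $u\oplus v$, and is at most $m/q$ otherwise.

Define $T'_i$ in the same way for the second copy, and consider
\[
 \frac14+\frac12\sum_{i=1}^m(T_i+T'_i).
\]
Up to an error of $m^2/q$, this equals $1/4$, $3/4$, or $5/4$ when zero,
one, or two of the copies have a sink. Hence
$\rk_\eps(H)\le1+2mq^2=n^{O(1)}$.

\subsubsection*{Error below $1/4$.}
Put $\gamma=(1-4\eps)/4$ and $\theta=e^{-\gamma^2m/2}$. Let $\mu_0$ be the
uniform distribution on pairs $(u,v)$. For $i\in[m]$, let $\mu_i$ be $\mu_0$
conditioned on $(u\oplus v)_{S_i}=s_i$, and let
$\mu_*=\frac1m\sum_{i=1}^m\mu_i$. Write $\mu_{i,j}=\mu_i\times\mu_j$ for the
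product distribution on the two copies.

\begin{claim}\label{clm:super}
For all functions $a(u,u')$ and $b(v,v')$ with values in $[0,1]$, the
product $W=a\otimes b$ satisfies
\[
 (1-\gamma)\big[\mu_{*,0}(W)+\mu_{0,*}(W)-\mu_{0,0}(W)\big]
 \le\mu_{*,*}(W)+3\theta .
\]
\end{claim}

\begin{proof}
For each fixed $u'$, trim $a(\cdot,u')$ as in Lemma~\ref{lem:flat} to obtain
functions $a_i(\cdot,u')$. Define $b_i$ in the same way, and put
$W_i=a_i\otimes b_i$. Apply parts (ii) and (iii) of the lemma for each fixed
$(u',v')$, and then average over $(u',v')$. This gives
\begin{equation}\label{eq:trim}
 \frac1m\sum_i\mu_{i,0}(W_i)\le\mu_{0,0}(W),\qquad
 \frac1m\sum_i\mu_{i,*}(W_i)\ge(1-\gamma)\mu_{0,*}(W)-\theta .
\end{equation}
The part that was trimmed away is
\[
 W-W_i=(a-a_i)\otimes b+a_i\otimes(b-b_i),
\]
a sum of two products of $[0,1]$-valued functions. Fix $(u,v)$, and apply
Lemma~\ref{lem:flat}(iii) to each of these products in the variables
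$(u',v')$. Since trimming only decreases a function, we obtain
\[
 \mu_{i,*}(W-W_i)\ge(1-\gamma)\,\mu_{i,0}(W-W_i)-2\theta .
\]
Averaging over $i$ and using \eqref{eq:trim} gives
\[
 \mu_{*,*}(W)-(1-\gamma)\mu_{0,*}(W)+\theta
 \ge(1-\gamma)\big[\mu_{*,0}(W)-\mu_{0,0}(W)\big]-2\theta .\qedhere
\]
\end{proof}

Suppose that a sum $A$ of $r$ nonnegative rank-one matrices approximates $H$
within $\eps$. Each summand has entries at most $2$, so it can be written as
$2\,a\otimes b$ with $a$ and $b$ taking values in $[0,1]$. Hence the
inequality of Claim~\ref{clm:super} holds for $A$, with $6r\theta$ in place
of $3\theta$.

We have $\mu_{*,0}(A),\mu_{0,*}(A)\ge1-\eps$ and $\mu_{*,*}(A)\le1+\eps$. A
uniform orientation has a sink with probability $m2^{1-m}$, so
$\mu_{0,0}(A)\le\eps+o(1)$. Therefore
\[
 6r\theta\ge(1-\gamma)(2-3\eps-o(1))-(1+\eps)
 \ge1-4\eps-2\gamma-o(1)=2\gamma-o(1).
\]
For large $m$ this gives
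$r\ge(\gamma/6)\,e^{\gamma^2m/2}=2^{\Omega(\sqrt n)}$.\qed

\appendix
\section{Proof of the Certificate Lemma}
\label{app:pcp}

\begin{proof}[Proof of Lemma~\ref{lem:pcp}]
Rewrite the circuit with AND, XOR, and NOT gates. After padding, we may
assume that it has exactly $w=\Theta(S)$ AND gates, where $w$ depends only
on $S$. Number them in topological order, and arrange that the last one
outputs $\lnot\Gamma(x,y)$. Let $\F$ be a field of characteristic two with
$200w\le|\F|<400w$, and fix distinct $\tau_1,\dots,\tau_w\in\F$. Encode
field elements in a basis over $\F_2$, so that XOR of encodings is field
addition.

A string $\pi$ of length $\ell=(2w-1)\log|\F|$ lists the coefficients of a
polynomial $\Pi$ of degree at most $2w-2$. Evaluate the circuit over $\F$,
with XOR as addition and NOT as addition of $1$, and with $\Pi(\tau_j)$
substituted for the output of the $j$-th AND gate. Let $\Lambda_1$ and
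$\Lambda_2$ be the polynomials of degree less than $w$ whose values at
$\tau_j$ are the two inputs of that gate in this evaluation. Declare $\pi$
valid if
\[
 \Pi=\Lambda_1\Lambda_2\qquad\text{and}\qquad\Pi(\tau_w)=0 .
\]

\textbf{Part (i).} Let $\Lambda_1^*$ and $\Lambda_2^*$ interpolate the true
inputs of the AND gates on $(x,y)$, and put $\Pi^*=\Lambda_1^*\Lambda_2^*$.
Each $\Pi^*(\tau_j)$ is the true output of gate $j$. Substituting these
values changes no wire, so $\Pi^*$ satisfies the polynomial identity.

Conversely, suppose that $\Pi$ satisfies the identity. If the substituted
outputs of the first $j-1$ gates are correct, then the inputs of gate $j$
are correct, and so is $\Pi(\tau_j)=\Lambda_1(\tau_j)\Lambda_2(\tau_j)$. By
induction all gate inputs are correct, and hence $\Pi=\Pi^*$. Finally,
$\Pi^*(\tau_w)=0$ exactly when $\Gamma(x,y)=1$.

\medskip
\textbf{Part (ii).} The players choose a uniform $r\in\F$. Each of the four
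values $\Pi(r)$, $\Lambda_1(r)$, $\Lambda_2(r)$, and $\Pi(\tau_w)$ is an
affine function of $x$, $y$, and the coefficients of $\Pi$. It is therefore
the sum of a term known to Alice and a term known to Bob. They exchange
these terms, and check that $\Pi(\tau_w)=0$ and
$\Pi(r)=\Lambda_1(r)\Lambda_2(r)$.

A valid string always passes. If an invalid string passes the first check,
then $\Pi-\Lambda_1\Lambda_2$ is a nonzero polynomial of degree at most
$2w-2$. It vanishes at $r$ with probability at most $(2w-2)/|\F|\le0.01$.
\end{proof}

\end{document}
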